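\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\disc}{\operatorname{disc}}

\newtheorem{ithm}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{subsection}

\begin{document}
\title{An Arithmetic Hwang--To Inequality for Modular Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varepsilon>0$, and let $P$ and $Q$ be distinct algebraic points of the modular curve $Y_0(4N)$, with $N$ large. We show that the proximity of $P$ to $Q$, summed over all places, is at most $\varepsilon$ times the sum of the heights of their $j$-invariants, up to an error $O_\varepsilon(\log N)$. The proof combines a monodromy argument with a construction of auxiliary functions on a variety which does not depend on $N$. We deduce that non-CM points of bounded degree on modular curves of large prime level generate fields of very small discriminant.
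\end{abstract}
\maketitle

\section{Introduction}
A theorem of Hwang and To \cite{HT} says that if a compact Riemann surface $X$ has large injectivity radius, then any irreducible curve in $X\times X$ other than the diagonal meets the diagonal in few points, compared with its hyperbolic volume. Inequalities of this kind underlie the proof of the geometric Frey--Mazur conjecture by Bakker and Tsimerman \cite{BT}. They are proved by hyperbolic geometry. Over a number field the corresponding statement would be that two distinct points of a modular curve of large level are never very congruent, compared with their heights. A geometric inequality yields such a statement by the functoriality of heights, but with an additive constant whose dependence on the level is uncontrolled. This dependence is important: the isogeny theorems only guarantee that a non-CM point of bounded degree and level $N$ has height at least a multiple of $\sqrt N$, so that even an error of size $N$ is too large.

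In this paper we prove the arithmetic statement with a logarithmic error. To formulate it, let $P\neq Q$ be points of $Y=Y_0(4N)$ defined over a number field $K$. For a place $v$ of $K$, put
\[
\delta_v(P,Q)=\inf\{|t|_v: f(0)=P,\ f(t)=Q\},
\]
where $f$ runs over the analytic maps from the open unit disc over $\C_v$ to $Y$. If there is no such map, put $\delta_v(P,Q)=1$. Set
\[
i(P,Q)=\sum_v \frac{[K_v:\Q_v]}{[K:\Q]}\log\frac1{\delta_v(P,Q)},
\]
which is independent of $K$. At an infinite place $\delta_v$ is the hyperbolic tangent of half the hyperbolic distance. At a finite place $v\nmid 2N$ where $j(P)$ is integral, the summand is the normalised intersection multiplicity of $P$ and $Q$. Thus $i(P,Q)$ is a logarithmic greatest common divisor, in the spirit of \cite{BCZ} and \cite{Sil05}. Write $h(P)$ for the height of $j(P)$.

\begin{ithm}\label{thm: intro main}
For each $\varepsilon>0$ there is a constant $c$ such that if $N\ge c$, then any two distinct points $P,Q\in Y_0(4N)(\Qbar)$ satisfy
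\[
i(P,Q)\le\varepsilon\bigl(h(P)+h(Q)\bigr)+c\log N.
\]
\end{ithm}
(This is Theorem \ref{thm: main}.) The degrees of $P$ and $Q$ are unrestricted, and there is no exceptional set. The factor $4$ serves only to remove the elliptic points. Our proof does not give an effective value of $c$.

We have not seen this statement formulated in print, and the usual methods stop at a fixed positive coefficient in place of $\varepsilon$. Liouville's inequality, applied to a single modular function, is limited by the linear growth of the gonality \cite{Abr}. The arithmetic Hodge index theorem \cite{Fal} leads to a coefficient close to $1/12$; see \cite{Par} for Arakelov-theoretic estimates on squares of modular curves which are explicit in the level.

The proof rests on the classical fact that all of the modular correspondences satisfy the same third order differential equation. The curves $Y_0(4N)$ are therefore leaves of one foliation on one fourfold. In Section \ref{sec: aux} we construct functions of two points of this fourfold which have small degree and vanish to high order as the points come together along a leaf. We do this modulo the ideal of an arbitrary subvariety, and use monodromy to control the subvarieties for which the construction fails. In Section \ref{sec: main} we apply the construction to the Zariski closure of a sequence of counterexamples, and conclude by Schwarz's lemma and the product formula. Counting jets along formal leaves is familiar from Bost's algebraicity criteria \cite{Bost}, and the use of a relation holding at many places at once goes back to the $G$-function method \cite{And}. The monodromy step is a simple statement of Ax--Lindemann type (cf.\ \cite{Pila}).

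Section \ref{sec: disc} contains an application to fields of definition. In general the discriminant of the field generated by an algebraic point of given degree is bounded only by a fixed power of its exponential height \cite{Sil84}. On modular curves the power can be made arbitrarily small.

\begin{ithm}
Let $d\ge1$ and $\varepsilon>0$. If $N$ is a sufficiently large prime, then every non-CM point $P$ of $Y_0(N)$ of degree at most $d$ satisfies
\[
\log|\disc\Q(P)|\le\varepsilon h(P).
\]
\end{ithm}
(This is Theorem \ref{thm: disc}.) It would be interesting to know whether $\varepsilon$ can be replaced by a negative power of $N$ in Theorem \ref{thm: intro main}.

\subsection{Notation}
We regard $\Qbar$ as a subfield of $\C$. If $v$ is a place of a number field $K$, then $|\cdot|_v$ extends the usual absolute value on $\Q_v$, the field $\C_v$ is a completed algebraic closure of $K_v$, and $n_v=[K_v:\Q_v]/[K:\Q]$. The height of $a\in K$ is $h(a)=\sum_vn_v\log^+|a|_v$. Constants implied by the symbol $\ll$ are absolute.

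Let $\HH$ be the upper half plane and let $\Gamma=\Gamma(2)/\{\pm1\}$. Legendre's function $\lambda:\HH\to\C\setminus\{0,1\}$ is a Galois covering with group $\Gamma$. If $j$ and $j'$ are the invariants of elliptic curves over $\Qbar$ related by an isogeny of degree $n$, then by Theorem 1.1 of \cite{Paz} we have
\begin{equation}\label{eq: isogeny height}
h(j')\le h(j)+12\log n+10.
\end{equation}

\section{Auxiliary functions}\label{sec: aux}
\subsection{}
The objects in this section do not depend on the level. Let
\[
A=\Qbar\bigl[x,\,y,\,(1-x)^{-1},\,(1-y)^{-1},\,u,\,u^{-1},\,r\bigr],\qquad V=\Spec A,
\]
and let $V^\circ\subset V$ be the open set where $xy\ne0$. Define a derivation $\partial$ of $A$ by
\[
\partial x=x,\quad \partial y=uy,\quad \partial u=r,\quad
\partial r=\frac{3r^2}{2u}+\frac{ux}{2(1-x)^2}-\frac{u^3y}{2(1-y)^2}.
\]
Let $\widetilde V=\{(\tau,g)\in\HH\times\PGL_2(\C):g\tau\in\HH\}$. We map $\widetilde V$ to $V^\circ(\C)$ by setting $x=\lambda(\tau)$ and $y=\lambda(g\tau)$, and letting $u$ and $r$ be the first and second derivatives of $\log y$ with respect to $\log x$, with $g$ held fixed. Every $2$-jet with nonzero first derivative is the jet of a unique M\"obius transformation. This map is therefore a Galois covering with group $\Gamma\times\Gamma$, acting by
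\[
(\gamma_1,\gamma_2)(\tau,g)=(\gamma_1\tau,\gamma_2g\gamma_1^{-1}).
\]
In particular a point $z\in V^\circ(\C)$ determines a double coset $[z]=\Gamma g\Gamma$. The Schwarzian derivative of $\tau$ with respect to $\log x$ is $x/(2(1-x)^2)$, so the chain rule for Schwarzian derivatives shows that the trajectories of $\partial$ lift to the curves on which $g$ is constant.

We use primes for the coordinates on the second factor of $V^\circ\times V^\circ$, and put $\xi=x'/x$ and $\eta=y'/y$. Let $B$ be the ring of functions generated by the two copies of $A$ together with $\xi^{\pm1}$ and $\eta^{\pm1}$. Then $Z=\Spec B$ is an open subset of the affine space with coordinates $x,y,u,r,\xi,\eta,u',r'$, and $V^\circ\times V^\circ$ is the open subset of $Z$ where $xy\neq0$. Let $e:B\to A$ be the map which is the identity on both copies of $A$ and sends $\xi$ and $\eta$ to $1$. It defines a closed subvariety $\Delta\cong V$ of $Z$, which meets $V^\circ\times V^\circ$ in the diagonal.

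Let $\partial'$ be the derivation $\partial$ acting on the second factor. It preserves $B$, since $\partial'\xi=\xi$ and $\partial'\eta=u'\eta$. Taylor expansion along its trajectories is the $A$-algebra homomorphism
\[
\Phi:B\to A[[t]],\qquad \Phi(F)=\sum_{k\ge0}e(\partial'^kF)\frac{t^k}{k!},
\]
where $A$ acts on $B$ through the first factor. As $\Phi(\xi)=\exp(t)$, the map $\Phi$ is surjective modulo every power of $t$.

The \emph{degree} of an element of $A$ or $B$ is the least degree of a polynomial expressing it in the generators listed above. There is a constant $c_0$ such that $\partial'$ raises degrees by at most $c_0$. Hence the coefficient of $t^k$ in $\Phi(F)$ has degree at most $\deg F+c_0k$.

\begin{thm}\label{thm: aux}
Let $W$ be an irreducible closed subvariety of $Z$ which meets $V^\circ\times V^\circ$ and is not contained in $\Delta$. Then at least one of the following holds.
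\begin{enumerate}
\item For every integer $s\ge1$ there are an integer $L\ge1$ and elements $F,G\in B$ such that $\deg F\le L$, the restrictions of $F$ and $G$ to $W$ are equal and nonzero, and $t^{sL}$ divides $\Phi(G)$.
\item There is a dense Zariski open subset $W^\circ$ of $W\cap(V^\circ\times V^\circ)$ such that $[z]$ is the same for all $(z,z')\in W^\circ(\C)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $I$ be the ideal of $W$, let $w=\dim W$, and put $J=\Phi(I)A[[t]]$. By the surjectivity noted above, $J+(t^k)=\Phi(I)+(t^k)$ for all $k$. The ideals
\[
\fb_k=\{a\in A: at^k\in J+(t^{k+1})\}
\]
increase with $k$, so they are equal to a single ideal $\fb$ for all $k\ge k_0$, say. The ideal $\fb_0=e(I)$ defines $W\cap\Delta$, so each ring $A/\fb_k$ is either zero or of dimension at most $w-1$.

Suppose first that $A/\fb$ is zero or has dimension at most $w-2$. We will prove (1). For each $k\le k_0$, choose finitely many generators $b$ of $\fb_k$ such that every $a\in\fb_k$ can be written as $\sum_b a_bb$ with $\deg a_b\le\deg a$. (Take a Gr\"obner basis, for a monomial order refining the degree, of the preimage of $\fb_k$ in the polynomial ring on the generators of $A$.) For each such $k$ and $b$ choose $G_{k,b}\in I$ with $\Phi(G_{k,b})\equiv bt^k\pmod{t^{k+1}}$. Let $c_1$ be an integer which is at least $c_0$ and at least each $\deg G_{k,b}+c_0(k_0+1)$, and put
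\[
M_L=\Bigl\{\sum_k a_kt^k:\deg a_k\le L+c_1k\text{ for all }k\Bigr\}.
\]
This space contains $\Phi(F)$ whenever $\deg F\le L$. We claim that for all $n$,
\begin{equation}\label{eq: division}
M_L\cap\bigl(J+(t^n)\bigr)\subset J+\bigl(M_L\cap(t^n)\bigr).
\end{equation}
Indeed, let $\varphi$ belong to the left hand side and have leading term $at^k$ with $k<n$. Then $a\in\fb_k=\fb_{k'}$, where $k'=\min(k,k_0)$. Write $a=\sum_ba_bb$ as above. The element $\sum_ba_bt^{k-k'}\Phi(G_{k',b})$ of $J$ has leading term $at^k$, and for $l\ge1$ its coefficient of $t^{k+l}$ has degree at most
\[
\deg a+\max_b\deg G_{k',b}+c_0(k_0+l)\le L+c_1(k+l).
\]
It therefore lies in $M_L$. Subtracting it from $\varphi$ and repeating proves the claim.

Since $(J+(t^k))/(J+(t^{k+1}))\cong A/\fb_k$, it follows from \eqref{eq: division} that the image of $M_L$ in $A[[t]]/(J+(t^{sL}))$ has dimension at most
\[
\sum_{k<sL}\dim\bigl(\text{image in $A/\fb_k$ of the elements of degree}\le L+c_1k\bigr).
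\]
Let $L\to\infty$ with $W$ and $s$ fixed. The terms with $k<k_0$ are $O(L^{w-1})$ and the others are uniformly $O(L^{w-2})$, so the sum is $O(L^{w-1})$. On the other hand, the elements of degree at most $L$ span a subspace of $B/I$ of dimension at least $L^w/w!$. Thus for large $L$ there is an $F\notin I$ of degree at most $L$ with $\Phi(F)\in J+(t^{sL})=\Phi(I)+(t^{sL})$. Subtracting a suitable element of $I$ from $F$ gives $G$, and (1) holds.

In the remaining case $A/\fb$ is nonzero of dimension $w-1$, and we will prove (2). Let $o\in\Delta(\C)$ lie on a component of $\Spec A/\fb$ of this dimension. The vector field $\partial'$ is transverse to $\Delta$, so its trajectories starting on $\Delta$ sweep out a germ of complex submanifold $\mathcal R$ of $Z(\C)$ at $o$. The completed local ring of $\mathcal R\cap W$ at $o$ is $S=\widehat A[[t]]/J\widehat A[[t]]$, where $\widehat A$ is the completion of $A\otimes\C$ at $o$. By flatness, the graded ring of $S$ for the $t$-adic filtration is $\bigoplus_k(\widehat A/\fb_k\widehat A)t^k$, which surjects onto $(\widehat A/\fb\widehat A)[t]$. A Noetherian local ring has the same dimension as its associated graded ring, so $\dim S\ge w$. Consequently $\mathcal R$ contains a local analytic branch of $W$ at $o$.

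Let $W^\circ$ be the smooth locus of $W\cap(V^\circ\times V^\circ)$, and let $U$ be a small open subset of $W^\circ(\C)\setminus\Delta$ lying in this branch. The functions $x$ and $x'$ are not both constant on $W$. Otherwise $\xi$ would be constant with value $\xi(o)=1$, whereas on $\mathcal R$ the equation $\xi=1$ cuts out $\Delta$.

On $U$ the second projection to $V^\circ$ is obtained from the first by moving along a trajectory of $\partial$. The two projections therefore have lifts to $\widetilde V$ of the form $(\tau,g)$ and $(\tau',g)$, with the same $g$. By analytic continuation this remains true on the universal cover of the connected manifold $W^\circ(\C)$. Let
\[
(\rho_1,\rho_2),\ (\rho_1',\rho_2'):\pi_1(W^\circ(\C))\to\Gamma\times\Gamma
\]
be the monodromy representations of the two lifts. Since $x$ or $x'$ is a dominant morphism to $\mathbb A^1\setminus\{0,1\}$, the image of $\rho_1$ or of $\rho_1'$ has finite index in $\Gamma$, and so is Zariski dense in $\PGL_2$.

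Put $d(\gamma)=\rho_1'(\gamma)^{-1}\rho_1(\gamma)$, and let $D$ be the group generated by all the $d(\gamma)$. The identity $\rho_2(\gamma)g\rho_1(\gamma)^{-1}=\rho_2'(\gamma)g\rho_1'(\gamma)^{-1}$ shows that each function $g\,d(\gamma)g^{-1}$ is constant. The identities
\[
d(\gamma\beta)=d(\beta)\cdot\rho_1(\beta)^{-1}d(\gamma)\rho_1(\beta)
=\rho_1'(\beta)^{-1}d(\gamma)\rho_1'(\beta)\cdot d(\beta)
\]
show that $D$ is normalised by the images of both $\rho_1$ and $\rho_1'$. As $\PGL_2$ is simple, $D$ is either trivial or Zariski dense.

If $D$ is trivial, then $\rho_1=\rho_1'$. The maps $\tau$ and $\tau'$ then define two polarised variations of Hodge structure of weight zero on the absolutely irreducible local system $\operatorname{Ad}\circ\rho_1$. The theorem of the fixed part (Theorem 7.22 of \cite{Sch}) says that on a smooth algebraic variety, the Hodge components of a flat section of a polarised variation are flat. The components of the identity map between our two variations are therefore scalars. So the identity has pure type, and since it is real the type is $(0,0)$. The two Hodge filtrations thus agree, which means that $\tau=\tau'$. This contradicts $W\not\subset\Delta$.

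Hence $D$ is Zariski dense, and its centraliser is trivial. Since conjugation by $g$ is constant on $D$, the function $g$ is constant, and (2) holds.
\end{proof}

\section{Proximity and heights}\label{sec: main}
\subsection{}
We now place the modular curves inside $V$. Let $N\ge2$ and $Y=Y_0(4N)$, with its usual model over $\Q$. The functions $\lambda(2\tau)$ and $\lambda(2N\tau)$ on $\Gamma_0(4N)\backslash\HH$ are defined over $\Q$, and each is a finite \'etale map from $Y$ to $\mathbb A^1\setminus\{0,1\}$. By a \emph{coordinate pair} $(x,y)$ we mean one of the $36$ pairs obtained by composing each of these two functions with one of the six automorphisms of $\mathbb A^1\setminus\{0,1\}$.

Given a coordinate pair, we may change the variable on $\HH$ so that
\[
Y(\C)=(\Gamma\cap\alpha^{-1}\Gamma\alpha)\backslash\HH,\qquad x=\lambda(\tau),\qquad y=\lambda(\alpha\tau),
\]
where $\alpha$ is a primitive integer matrix of determinant $N$. Setting $u=d\log y/d\log x$ and $r=du/d\log x$ gives a morphism $z:Y\to V^\circ$, defined over $\Q$, which carries $x\,d/dx$ to $\partial$. It is induced by $\tau\mapsto(\tau,\alpha)$. Thus $z$ is injective, and $[z(P)]=\Gamma\alpha\Gamma$ for every $P\in Y(\C)$. In particular $[z(P)]$ determines $N$.

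For $a\in\C_v\setminus\{0,1\}$ put
\[
\ell_v(a)=\log\max\bigl(1,|a|_v,|1-a|_v^{-1}\bigr),\qquad m_v(a)=\ell_v(a)+\log^+|a|_v^{-1}.
\]
For $P\in Y(\C_v)$ put
\[
\kappa_v(P)=\begin{cases}\log|2N|_v^{-1}&\text{if $v$ is finite},\\
\log\bigl(2+m_v(x(P))+m_v(y(P))\bigr)&\text{if $v$ is infinite.}\end{cases}
\]
We will use Schottky's theorem in the form proved in \cite{Ahl}: a holomorphic function $\varphi$ on the complex unit disc which omits $0$ and $1$ satisfies $\log|\varphi(t)|\le3(7+\log^+|\varphi(0)|)$ for $|t|\le1/2$. Applying this to $\varphi$, $1/\varphi$ and $1/(1-\varphi)$ gives, for infinite $v$,
\begin{equation}\label{eq: Schottky}
m_v(\varphi(t))\ll1+m_v(\varphi(0))\qquad(|t|\le1/2).
\end{equation}

\begin{lemma}\label{lem: jets}
For every place $v$, at every point $P\in Y(\C_v)$ we have
\[
\log\max\bigl(|u|_v,|u|_v^{-1},|r|_v\bigr)\ll\ell_v(x)+\ell_v(y)+\kappa_v(P).
\]
\end{lemma}

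\begin{proof}
Exchanging $x$ and $y$ replaces $\alpha$ by its adjugate and $u$ by $u^{-1}$, so it is enough to bound $u$ and $r$.

Suppose that $v$ is infinite, and let $\rho=\frac12\exp(-2\ell_v(x(P)))$. The function $x(P)\exp(\zeta)$ omits $0$ and $1$ on the disc $|\zeta|<\rho$, so it lifts to a map to $Y$ sending $0$ to $P$. This makes $y$ a holomorphic function of $\zeta$ which omits $0$ and $1$. By \eqref{eq: Schottky}, the real part of $\log y$ has absolute value $\ll1+m_v(y(P))$ for $|\zeta|\le\rho/2$. The Borel--Carath\'eodory inequality then bounds the first two derivatives of $\log y$ at $0$ by a constant times $\rho^{-2}(1+m_v(y(P)))$. These derivatives are $u(P)$ and $r(P)$.

Suppose that $v$ is finite. Let $\vartheta=(\sum_{n\in\Z}e^{\pi in^2\tau})^4$, a modular form of weight $2$ for $\Gamma(2)$ with no zeros on $\HH$, and let $\mathcal D=(\pi i)^{-1}d/d\tau$. We have the classical identities $\mathcal Dx=x(1-x)\vartheta$ and
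\[
\frac{E_4}{\vartheta^2}=1-x+x^2,\quad
\frac{E_6}{\vartheta^3}=\frac{(1+x)(2-x)(1-2x)}2,\quad
\frac{\Delta_{12}}{\vartheta^6}=\frac{x^2(1-x)^2}{256},
\]
where $\Delta_{12}$ is the discriminant form. Let $f$ be a holomorphic form of weight $2k$ for $\Gamma\cap\alpha^{-1}\Gamma\alpha$ all of whose translates $f|\gamma$, for $\gamma\in\SL_2(\Z)$, have algebraic integers as Fourier coefficients. The elementary symmetric functions of the translates are isobaric polynomials in $E_4,E_6,\Delta_{12}$ whose coefficients are algebraic integers. It follows that on $Y(\C_v)$ we have
\[
|f/\vartheta^k|_v\le\bigl(|2|_v^{-2}\max(1,|x|_v)\bigr)^k.
\]

Put $\vartheta_\alpha=\vartheta|\alpha$, normalised so that $\mathcal Dy=y(1-y)\vartheta_\alpha$. Put $R=\vartheta\,\mathcal D\vartheta_\alpha-\vartheta_\alpha\mathcal D\vartheta$, which has weight $6$ and whose formation commutes with translation by $\SL_2(\Z)$. Every translate of $\vartheta$ lies in $\Z[[e^{\pi i\tau}]]$, and every translate of $\vartheta_\alpha$ has the form $(a/d)(\vartheta|\gamma)((a\tau+b)/d)$ with $ad=N$. So the preceding bound applies to $f=N\vartheta_\alpha$ and to $f=N^2R$. Finally, the functions
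\[
u=\frac{(1-y)\vartheta_\alpha}{(1-x)\vartheta},\qquad r=\frac{\mathcal Du}{(1-x)\vartheta}
\]
are fixed polynomials over $\Z$ in $x$, $y$, $(1-x)^{-1}$, $\vartheta_\alpha/\vartheta$ and $R/\vartheta^3$, and the lemma follows.
\end{proof}

Now let $P\in Y(\Qbar)$. By \eqref{eq: isogeny height}, the heights of $x(P)$ and $y(P)$ are $\ll h(P)+\log N$. We also have $\sum_vn_vm_v(a)\le3h(a)+\log2$. The concavity of the logarithm therefore gives
\begin{equation}\label{eq: kappa}
\sum_vn_v\kappa_v(P)\ll\log N+\log(2+h(P)),
\end{equation}
and summing Lemma \ref{lem: jets} over all places gives
\begin{equation}\label{eq: heights}
h(x(P))+h(y(P))+h(u(P))+h(r(P))\ll h(P)+\log N.
\end{equation}

\begin{thm}\label{thm: main}
For each $\varepsilon>0$ there is a constant $c$ such that if $N\ge c$, then any two distinct points $P,Q\in Y_0(4N)(\Qbar)$ satisfy
\[
i(P,Q)\le\varepsilon\bigl(h(P)+h(Q)\bigr)+c\log N.
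\]
\end{thm}

\begin{proof}
Given a coordinate pair, say that $P$ is \emph{reduced at $v$} if
\[
|x(P)|_v\le\min(1,|1-x(P)|_v)\quad\text{and}\quad|y(P)|_v\le\min(1,|1-y(P)|_v).
\]
In this case $|1-x(P)|_v$ and $|1-y(P)|_v$ are equal to $1$ if $v$ is finite, and are at least $1/2$ if $v$ is infinite. For each $v$, the point $P$ is reduced for the coordinate pair which minimises $|x(P)|_v$ and $|y(P)|_v$. Let $i^*(P,Q)$ be the part of the sum $i(P,Q)$ coming from the places at which $P$ is reduced. Then $i^*(P,Q)\ge i(P,Q)/36$ for some coordinate pair.

Suppose that the theorem fails for some $\varepsilon$. For every $n\ge2$ we can then find a level $N_n\ge n$, distinct points $P_n,Q_n$ of $Y_0(4N_n)$, and a coordinate pair, such that
\begin{equation}\label{eq: counterexample}
36\,i^*(P_n,Q_n)>\varepsilon H_n+n\log N_n,\qquad H_n:=h(P_n)+h(Q_n).
\end{equation}
The points $w_n=(z(P_n),z(Q_n))$ lie in $V^\circ\times V^\circ$, and they lie outside $\Delta$ because $z$ is injective. Let $W$ be minimal among the closed subsets of $Z$ which contain $w_n$ for infinitely many $n$, and discard the other values of $n$. Then $W$ is irreducible, and each proper closed subset of $W$ contains $w_n$ for only finitely many $n$.

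Alternative (2) of Theorem \ref{thm: aux} cannot hold for $W$, because $[z(P_n)]$ determines $N_n$ and $N_n\to\infty$. So alternative (1) holds. Let $s\ge1$, to be chosen below, let $L,F,G$ be as in (1), and put $T=sL$. For all large $n$ we have
\[
\beta_n:=F(w_n)=G(w_n)\ne0.
\]
From now on $C$ denotes a constant which may depend on $F$, $G$ and $T$, but not on $n$ or on a place. Fix an expression for $G$ as a polynomial in the generators of $B$. Let $\|G\|_v$ be the maximum of the absolute values of its coefficients if $v$ is finite, and their sum if $v$ is infinite. We work over a number field which contains these coefficients and over which $P_n$ and $Q_n$ are defined.

\begin{lemma}\label{lem: Schwarz}
If $P_n$ is reduced at $v$, then
\[
T\log\frac1{\delta_v(P_n,Q_n)}\le\log^+|\beta_n|_v^{-1}+\log^+\|G\|_v+C\kappa_v(P_n).
\]
\end{lemma}

\begin{proof}
We omit the index $n$, and we may assume that $\delta_v(P,Q)<1$. Let $f$ be an analytic map from the unit disc to $Y$ with $f(0)=P$ and $f(t_0)=Q$. It suffices to prove the inequality with $|t_0|_v$ in place of $\delta_v(P,Q)$. Put
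\[
\psi(t)=G\bigl(z(P),z(f(t))\bigr).
\]
As $e(\partial'^kG)=0$ for $k<T$, and $z$ carries $x\,d/dx$ to $\partial$, the function $G(z(P),z(\cdot))$ on $Y$ vanishes to order at least $T$ at $P$. Thus $\psi$ is analytic on the disc, vanishes to order at least $T$ at $0$, and satisfies $\psi(t_0)=\beta$.

Suppose that $v$ is finite. The pullbacks by $f$ of $x$, $1-x$, $y$ and $1-y$ have no zeros, so their absolute values are constant. Hence $|\xi|_v=|\eta|_v=1$ at $(z(P),z(f(t)))$, and $\ell_v(x)=\ell_v(y)=0$ at $f(t)$. By Lemma \ref{lem: jets}, $|\psi|_v$ is at most $\|G\|_v\exp(C\kappa_v(P))$ on the whole disc. Schwarz's lemma gives
\[
|\beta|_v\le\|G\|_v\exp(C\kappa_v(P))\,|t_0|_v^T,
\]
as required.

Suppose that $v$ is infinite, and put $\mu=\exp(\kappa_v(P))\ge2$. By \eqref{eq: Schottky} we have $m_v(x(f(t)))+m_v(y(f(t)))\ll\mu$ for $|t|\le1/2$. The derivatives of $\log(x\circ f)$ and $\log(y\circ f)$ are therefore $\ll\mu$ for $|t|\le1/4$. So there is an absolute constant $c_2\in(0,1/4)$ such that for $|t|\le c_2/\mu$ we have $|\xi-1|,|\eta-1|\le1/4$ at $(z(P),z(f(t)))$. For such $t$, the quantities $\ell_v(x)$ and $\ell_v(y)$ at $f(t)$ are at most $\log4$, and $\kappa_v(f(t))\ll\log\mu$. By Lemma \ref{lem: jets}, $|\psi(t)|\le\|G\|_v\mu^C$ on this smaller disc. If $|t_0|\le c_2/\mu$, then Schwarz's lemma gives
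\[
|\beta|_v\le\|G\|_v\mu^C(\mu|t_0|/c_2)^T,
\]
and the inequality follows. If $|t_0|>c_2/\mu$, then $T\log(1/|t_0|)\le C\log\mu$ already.
\end{proof}

We sum Lemma \ref{lem: Schwarz}, with weights $n_v$, over the places at which $P_n$ is reduced. The product formula gives $h(\beta_n^{-1})=h(\beta_n)$, and $\sum_vn_v\log^+\|G\|_v$ does not depend on the number field. Using \eqref{eq: kappa}, we obtain
\[
T\,i^*(P_n,Q_n)\le h(\beta_n)+C\bigl(\log N_n+\log(2+H_n)\bigr).
\]
To bound $h(\beta_n)$ we use $F$ rather than $G$. By \eqref{eq: heights}, the value at $w_n$ of each generator of $B$ has height $\ll H_n+\log N_n$. Since $\deg F\le L$, there is an \emph{absolute} constant $c_3$ such that
\[
h(\beta_n)\le c_3L(H_n+\log N_n)+C.
\]
Choose $s\ge72c_3/\varepsilon$. Dividing by $T=sL$ and comparing with \eqref{eq: counterexample}, we find that
\[
\frac\varepsilon2H_n+n\log N_n\le C\bigl(\log N_n+\log(2+H_n)\bigr)
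\]
for all large $n$ in our sequence. This is impossible, because $C\log(2+H)-\varepsilon H/2$ is bounded above for $H\ge0$.
\end{proof}

\section{Discriminants of points of bounded degree}\label{sec: disc}
\subsection{}
A prime of good reduction which ramifies in the field of definition of a point forces a congruence between the point and one of its conjugates. Theorem \ref{thm: main} limits the number of such primes. To absorb the term $\log N$ we use Th\'eor\`eme 1.4 of \cite{GR}, which implies that two geometrically isogenous elliptic curves over a field of degree at most $d$ are related by an isogeny of degree $O_d(\max(1,h(j))^2)$, where $j$ is the invariant of either curve.

\begin{thm}\label{thm: disc}
Let $d\ge1$ and $\varepsilon>0$. If $N$ is a sufficiently large prime, then every non-CM point $P$ of $Y_0(N)$ of degree at most $d$ satisfies
\[
\log|\disc\Q(P)|\le\varepsilon h(P).
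\]
\end{thm}

\begin{proof}
Let $j$ and $j'$ be the invariants of the source and target of the isogeny given by $P$. As there is no complex multiplication, $N$ is the least degree of an isogeny between these curves. The result just quoted shows that for large $N$, the height $h(P)$ is at least a positive multiple of $\sqrt N$, depending only on $d$.

The exponent of any prime in $\disc\Q(P)$ is bounded in terms of $d$. It therefore suffices to show that $\sum\log p$, taken over the primes $p$ ramified in $\Q(P)$, is an arbitrarily small multiple of $h(P)$ once $N$ is large. The primes dividing $2N$ contribute at most $\log2N$, so we may ignore them.

Lift $P$ to a point $\widetilde P$ of $Y_0(4N)$, of degree at most $6d$. Let $M$ be the Galois closure of $\Q(\widetilde P)$, and let $m=[M:\Q]\le(6d)!$. For each ramified $p\nmid2N$, choose a place $v|p$ of $M$ and an element $\sigma$ of the inertia group at $v$ with $\sigma\widetilde P\neq\widetilde P$. Note that $n_v\ge1/m$.

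Suppose that $j$ is integral at $v$. The curve $Y_0(4N)$ has a smooth model over $\Z[1/2N]$ which is finite over the $j$-line \cite{KM}. The points $\widetilde P$ and $\sigma\widetilde P$ are $v$-integral on this model and have the same reduction. They therefore lie in a common residue disc, so $\delta_v(\widetilde P,\sigma\widetilde P)\le p^{-1/m}$. Given $\varepsilon'>0$, Theorem \ref{thm: main} shows that for large $N$ the total contribution of such primes is at most
\[
m^2\sum_{\sigma\widetilde P\ne\widetilde P}i(\widetilde P,\sigma\widetilde P)\le m^3\bigl(2\varepsilon'h(P)+c(\varepsilon')\log N\bigr).
\]

Suppose instead that $j$ is not integral at $v$. As $N$ is prime, Tate's uniformisation gives $\log|j'|_v=N^{\pm1}\log|j|_v$. Both $j$ and $j'$ lie in $M$, so the larger of these two positive numbers is at least $N(\log p)/m$. By \eqref{eq: isogeny height}, the total contribution of such primes is at most
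\[
\frac{m^2}N\bigl(h(j)+h(j')\bigr)\le\frac{m^2}N\bigl(2h(P)+12\log N+10\bigr).
\]
The theorem follows on taking first $\varepsilon'$ small and then $N$ large.
\end{proof}

\end{document}
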